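\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\units}[1]{(\mathbb{Z}/#1\mathbb{Z})^\times}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\subjclass[2020]{Primary 11N05, 11N13; Secondary 11N25, 11N36}
\keywords{consecutive primes, semiprimes, residue classes, sieve methods, entropy}

\begin{document}
\title[Patterns of every length]{Residue Class Patterns of Every Length among Consecutive Primes and Semiprimes}
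\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is conjectured that all $\varphi(q)^m$ patterns of $m$ reduced residue classes modulo $q$ occur infinitely often among consecutive primes. We prove that for almost all primes $q$, at least
\[
\left(\varphi(q)-(\log q)^{2+\e}\right)^m
\]
of them do, for every $m$ simultaneously. For an arbitrary modulus we obtain at least $(\varphi(q)/(5000\log q))^m$ patterns.

For consecutive products of two primes we prove the conjecture in full, for all patterns of all lengths, for many moduli. It holds for at least one of $q=3,4,5$, for every prime $q$ outside a set whose sum of reciprocals is at most $\log 4$, and for a set of integers $q$ of logarithmic density at least $1/4$. The proof uses the Maynard--Tao sieve in a random configuration, where each prime found by the sieve produces a semiprime in many different intervals. An entropy argument then shows that one of these intervals contains the required semiprimes and no others.
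\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The residue classes of consecutive primes are expected to behave like independent random variables. In particular, no finite pattern of reduced classes should be forbidden. Let $p_n$ be the $n$-th prime. We call $\mathbf a=(a_1,\ldots,a_m)$ with $a_i\in\units q$ a \emph{pattern modulo $q$}, and say that it is \emph{attained by the primes} if there are infinitely many $n$ with
\[
p_{n+i}\equiv a_i\Mod q\qquad(1\le i\le m).
\]
Let $\cN(q,m)$ be the number of such patterns of length $m$. The prime tuples conjecture implies the following.

\begin{conj}\label{conj:main}
For all $q\ge3$ and $m\ge1$ we have $\cN(q,m)=\varphi(q)^m$.
\end{conj}

Lemke Oliver and Soundararajan \cite{LOS} give precise predictions for the frequency of each pattern, but little has been proved. The case $m=1$ is Dirichlet's theorem, and the case $\varphi(q)=m=2$ goes back to Knapowski and Tur\'an \cite{KT}. Shiu \cite{Shiu} proved that every constant pattern is attained; see \cite{BFT,MayDense} for stronger forms obtained from the Maynard--Tao sieve \cite{May}.

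Lau \cite{Lau} studied the size of $\cN(q,m)$. He deduced from Shiu's theorem that $\cN(q,m)\ge m\varphi(q)$. For squarefree $q$ and large $m$ he proved that $\cN(q,m)\gg m\varphi(q)^2/(\log m)^{10}$ if $\varphi(q)$ exceeds a suitable multiple of $(\log m)^2$, and that
\begin{equation}\label{eq:lau}
\cN(q,m)\gg e^{-O(m\log\log m/\log m)}\varphi(q)^{m/\lceil\log m\rceil}\qquad\text{if }\varphi(q)>8e^2m\log m.
\end{equation}
For a fixed modulus and $m\to\infty$, only the linear bound applies. Our first result reaches the conjectured exponent of $\varphi(q)$, with no relation between $q$ and $m$. For almost all prime moduli it also gives the conjectured base of the exponential, apart from an additive error which is a power of $\log q$.

\begin{thm}\label{thm:primes}
\textup{(i)} For all $q\ge3$ and $m\ge1$,
\[
\cN(q,m)\ge\left(\frac{\varphi(q)}{5000\log q}\right)^m.
\]
\textup{(ii)} Let $\e>0$. All but $O_\e(X/(\log X)^{1+\e})$ primes $q\le X$ satisfy
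\[
\cN(q,m)\ge\left(\varphi(q)-(\log q)^{2+\e}\right)^m\qquad\text{for every }m\ge1.
\]
\end{thm}

For example, part (ii) shows that for almost all primes $q$, a proportion $1-o(1)$ of the patterns of any length $m\le q/(\log q)^3$ are attained.

Theorem \ref{thm:primes} does not give every pattern, and Conjecture \ref{conj:main} remains open for each $q$. It is natural to ask whether every pattern can be found in a sequence close to the primes. Kimmel and Kuperberg considered sums of two squares. They obtained all admissible patterns of length $3$ in \cite{KK1}, and concatenations of two constant patterns to odd squarefree moduli in \cite{KK1,KK2}. The obstacle to going further is that a sieve can show that several bins each contain a member of the sequence, but does not control how many members they contain.

We overcome this obstacle for the much sparser sequence of \emph{semiprimes}, the products of two distinct primes, whose small gaps were studied by Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m \cite{GGPY1}. The argument applies to any fixed number $\ell\ge2$ of prime factors.

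\begin{defn}\label{defn:attain}
Fix $\ell\ge2$. A pattern $(a_1,\ldots,a_m)$ modulo $q$ is \emph{$\ell$-attainable} if there are integers $h_1<\cdots<h_m$ and infinitely many $n$ such that
\begin{enumerate}
\item each $n+h_i$ is a product of $\ell$ distinct primes and is congruent to $a_i$ modulo $q$;
\item every other integer in $[n+h_1,n+h_m]$ has more than $\ell$ prime factors, counted with multiplicity.
\end{enumerate}
The modulus $q$ is \emph{$\ell$-complete} if every pattern modulo $q$, of every length, is $\ell$-attainable.
\end{defn}

If $q$ is $2$-complete, then Conjecture \ref{conj:main} holds for this $q$ and all $m$ with semiprimes in place of primes, and each pattern even occurs infinitely often in intervals of bounded length. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\ell\ge2$ and $q\ge3$, and let $\mu$ be any probability measure on $\units q$. There is a set $U\subseteq\units q$ with $\mu(U)\ge1/4$ such that every pattern with entries in $U$, of every length, is $\ell$-attainable.
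\end{thm}

In particular, for every $q$ there are at least $\varphi(q)/4$ classes which consecutive semiprimes visit in every possible order. Applying the theorem to a common multiple of several moduli, we obtain all the classes for many moduli. As far as we know, the existence of a $2$-complete modulus $q\ge3$ was not known before.

\begin{cor}\label{cor:complete}
Fix $\ell\ge2$.
\begin{enumerate}
\item At least one of $3$, $4$ and $5$ is $\ell$-complete.
\item If $q_1,\ldots,q_t$ are pairwise coprime and none is $\ell$-complete, then
\[
\prod_{i=1}^t\left(1-\frac1{\varphi(q_i)}\right)\ge\frac14.
\]
In particular, the sum of $1/(q-1)$ over the primes $q$ which are not $\ell$-complete is at most $\log4$.
\item The $\ell$-complete moduli have logarithmic density at least $1/4$.
\item Let $\mathcal A$ be a set of $s$ non-zero integers. Among the primes $q$ dividing no element of $\mathcal A$, all but at most $s\log4$ have the property that every pattern modulo $q$ with entries in $\mathcal A$ is $\ell$-attainable.
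\end{enumerate}
\end{cor}

For instance, by (4), every finite sequence of signs $\pm1$ occurs infinitely often as the residues of consecutive semiprimes modulo $q$, for all primes $q$ with at most two exceptions. The proof does not identify the exceptions, nor which of the moduli in (1) is complete.

\section{Outline}
Both theorems start from the same sieve result, Proposition \ref{prop:sieve}. Given an admissible family of linear forms divided into large bins, it provides a probability distribution under which each bin contains about $\eta$ primes on average, and pairs of primes are at most about four times as frequent as they would be under independence. This is a form of the sieve of Banks, Freiberg and Maynard \cite{BFM}. We use it with $\eta$ small, so that an occupied bin usually contains exactly one prime. In Section \ref{sec:construction} we prescribe the residue class of each bin, and give every other integer in the interval many prime factors.

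For Theorem \ref{thm:main} we need to select a few occupied bins and discard all the others. We index the bins by the points $v$ of a grid $[r]^d$, and arrange that the integers in bin $v$ are divisible by
\[
D_v=u_{1,v_1}u_{2,v_2}\cdots u_{d,v_d},
\]
where, for $\ell=2$, the $u_{i,j}$ are distinct primes. The sieve looks for primes among the quotients by $D_v$. If $T$ is a line of the grid parallel to an axis, let $D_T$ be the greatest common divisor of the $D_v$ with $v\in T$. Dividing the whole interval by $D_T$ gives a new interval, whose semiprimes come precisely from the primes in the bins on $T$. Multiplying the values of linear forms by fixed integers is a device of Heath-Brown \cite{HB} and of \cite{GGPY2}. Here its purpose is to make each bin appear in $d$ different intervals.

We assign residue classes to the bins at random, and delete some bins at random. The primes may depend on these choices in any way. However, the state of a bin carries a bounded amount of information, while the bin lies on many lines. We show in Section \ref{sec:entropy} that on a typical line the bins therefore behave independently, conditionally on some hidden data. Hence there are lines on which all the unwanted bins have been deleted and the wanted ones remain occupied. The proof is completed in Section \ref{sec:main}.

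Theorem \ref{thm:primes} is proved in Section \ref{sec:count}. As in \cite{Lau}, every long sequence of classes yields an attained pattern, and we bound the number of sequences that can yield the same one. Since $\eta$ is small, we lose only a factor $O(\log q)$ for each entry. We then apply this bound with $q$ equal to the product of all primes up to $X$. The loss is shared between these primes, so most of them suffer almost none of it.

\section{Notation}
We write $[r]=\{1,\ldots,r\}$. The letter $p$ denotes a prime, $\mathbf 1_{\mathbb P}$ is the indicator function of the primes, and $[d,d']$ is a least common multiple. In Section \ref{sec:sieve} only, $\mu$ is the M\"obius function. A \emph{linear form} is a polynomial $\cL(n)=\alpha n+\beta$ with $\alpha,\beta\in\mathbb Z$ and $\alpha>0$. A finite family of linear forms is \emph{admissible} if no two are proportional and no prime divides their product for every integer $n$.

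We write $\Pr$ and $\E$ for probability and expectation, and $\Ent$ and $\Inf$ for Shannon entropy and mutual information, with natural logarithms. The standard facts about entropy that we use are in \cite{CT}. If $Y\ge0$ is a random variable and $0\le t<\E Y$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:PZ}
\Pr(Y\ge t)\ge\frac{(\E Y-t)^2}{\E Y^2}.
\end{equation}

\section{A Maynard--Tao Sieve with Sparsely Occupied Bins}\label{sec:sieve}
The estimates in this section follow \cite[Section 4]{BFM}. We give the details because our forms have different leading coefficients.

Let $\cL_i(n)=\alpha_in+\beta_i$, $i\in[K]$, be a fixed admissible family, and let $x\to\infty$. Put
\[
W=\prod_{p\le\log\log\log x}p,\qquad B=\frac{\varphi(W)}W\log x,
\]
and choose $n_0$ such that every $\cL_i(n_0)$ is coprime to $W$. We write $\sum^*$ for a sum over $x<n\le2x$ with $n\equiv n_0\Mod W$. For a smooth compactly supported $g:[0,\infty)\to\mathbb R$, let $s(g)$ be the supremum of its support, and set
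\[
\lambda_g(n)=\sum_{d\mid n}\mu(d)\,g\!\left(\frac{\log d}{\log x}\right).
\]

\begin{lem}\label{lem:sums}
Let $g_i,h_i$ be fixed smooth compactly supported functions on $[0,\infty)$, and put $c_i=\int_0^\infty g_i'h_i'$.
\begin{enumerate}
\item If $\sum_{i=1}^K(s(g_i)+s(h_i))<1$, then
\[
\sideset{}{^*}\sum_n\prod_{i=1}^K\lambda_{g_i}(\cL_i(n))\lambda_{h_i}(\cL_i(n))=\left(\prod_{i=1}^Kc_i+o(1)\right)\frac x{WB^K}.
\]
\item If $\sum_{i=2}^K(s(g_i)+s(h_i))<1/2$, then
\[
\sideset{}{^*}\sum_n\mathbf 1_{\mathbb P}(\cL_1(n))\prod_{i=2}^K\lambda_{g_i}(\cL_i(n))\lambda_{h_i}(\cL_i(n))=\left(\prod_{i=2}^Kc_i+o(1)\right)\frac x{WB^K}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We use \cite[Lemma 4.1]{Poly}. It states that for a fixed finite index set $\mathcal I$,
\begin{equation}\label{eq:poly}
\sideset{}{'}\sum_{d_i,d_i'\ (i\in\mathcal I)}\ \prod_{i\in\mathcal I}\frac{\mu(d_i)\mu(d_i')}{[d_i,d_i']}\,g_i\!\left(\frac{\log d_i}{\log x}\right)h_i\!\left(\frac{\log d_i'}{\log x}\right)=\left(\prod_{i\in\mathcal I}c_i+o(1)\right)B^{-|\mathcal I|},
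\end{equation}
where $W$ and the $[d_i,d_i']$ are restricted to be pairwise coprime, and that the same holds with $\varphi([d_i,d_i'])$ in the denominator.

For large $x$, every prime dividing some $\alpha_i$, or some $\alpha_i\beta_j-\alpha_j\beta_i$ with $i\ne j$, divides $W$. So when we expand the divisor sums, only terms satisfying the coprimality restriction contribute. Write $D=\prod_i[d_i,d_i']$. In (1) the number of $n$ belonging to a given term is $x/(WD)+O(1)$. The errors total $O(x^{1-c})$ for some $c>0$, and \eqref{eq:poly} gives the main term.

In (2) we count the primes in $(\cL_1(x),\cL_1(2x)]$ which lie in one reduced class modulo $\alpha_1WD$. As $\varphi(\alpha_1W)=\alpha_1\varphi(W)$, their expected number is
\[
\frac{1}{\varphi(\alpha_1WD)}\int_{\cL_1(x)}^{\cL_1(2x)}\frac{dt}{\log t}=(1+o(1))\frac{x}{WB\,\varphi(D)},
\]
where the $o(1)$ does not depend on $D$. Now \eqref{eq:poly} gives the main term. The moduli are at most $x^{1/2-c}$ for some $c>0$, and each arises from at most $\tau(D)^{O(1)}$ terms, where $\tau$ is the divisor function. By the Cauchy--Schwarz inequality, the trivial bound and the Bombieri--Vinogradov theorem, the errors total $O(x(\log x)^{-2K-2})$.
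\end{proof}

For a compactly supported $F\in L^2((0,\infty)^K)$ and distinct $i,j\in[K]$, define
\[
I(F)=\int F^2,\qquad J_i(F)=\int\left(\int F\,dt_i\right)^2,\qquad J_{ij}(F)=\int\left(\iint F\,dt_i\,dt_j\right)^2,
\]
where each outer integral is over the remaining variables.

\begin{lem}\label{lem:function}
Let $C>0$ and $0<\delta<1$. For all sufficiently large $K$ there is a finite sum
\[
F(t_1,\ldots,t_K)=\sum_\nu\prod_{i=1}^Kg_{i,\nu}'(t_i),
\]
with $g_{i,\nu}$ smooth and $\sum_is(g_{i,\nu})\le\delta$ for each $\nu$, such that $I(F)>0$ and
\[
\left|\frac{J_i(F)}{I(F)}-\frac CK\right|<\frac{\delta C}K,\qquad\frac{J_{ij}(F)}{I(F)}<(1+\delta)\frac{C^2}{K^2}\qquad(i\ne j).
\]
\end{lem}

\begin{proof}
The ratio $(\int f)^2/\int tf(t)^2\,dt$ is unchanged when $f(t)$ is replaced by $af(bt)$ with $a,b>0$. It is at least $\log(1+T)$ when $f(t)=\mathbf 1_{[0,T]}(t)/(1+t)$. So there is a compactly supported $f\ge0$ with
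\[
\int f^2=1,\qquad\left(\int f\right)^2=C,\qquad\int tf(t)^2\,dt<\frac\delta2.
\]
Let $F_K$ equal $\prod_i\sqrt Kf(Kt_i)$ on the open simplex $\sum_it_i<\delta$, and $0$ elsewhere. If the $t_i$ are independent with density $Kf(Kt)^2$, then each is $O(1/K)$, and by the law of large numbers $\sum_it_i<3\delta/4$ with probability tending to $1$. Hence, as $K\to\infty$,
\[
I(F_K)=1+o(1),\qquad J_i(F_K)=(1+o(1))\frac CK,\qquad J_{ij}(F_K)\le\frac{C^2}{K^2}.
\]
Thus $F_K$ satisfies the required strict inequalities for large $K$. For fixed $K$ the functionals are continuous on $L^2$ of the simplex. We may therefore replace $F_K$ by a finite sum of products $\prod_if_{i,\nu}(t_i)$ of smooth functions, each product supported in a closed box inside the simplex. Take $g_{i,\nu}(t)=-\int_t^\infty f_{i,\nu}$.
\end{proof}

\begin{prop}\label{prop:sieve}
Let $L\ge1$ and $\eta,\e\in(0,1]$, and let $k$ be sufficiently large in terms of $L,\eta,\e$. Let $\cL_{b,j}$, with $b\in[L]$ and $j\in[k]$, be an admissible family. Then there is a random set $\cP\subseteq[L]\times[k]$ with the following properties.
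\begin{enumerate}
\item Each value that $\cP$ takes with positive probability equals $\{(b,j):\cL_{b,j}(n)\text{ is prime}\}$ for infinitely many $n\ge1$.
\item The numbers $X_b=\#\{j:(b,j)\in\cP\}$ satisfy, for all $b$ and all $b'\ne b$,
\[
|\E X_b-\eta|\le\e\eta,\qquad\E X_bX_{b'}\le(4+\e)\eta^2,\qquad\E X_b(X_b-1)\le(4+\e)\eta^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Relabel the forms as $\cL_1,\ldots,\cL_K$, where $K=Lk$. Let $\delta$ be small in terms of $\e$, and take $F$ from Lemma \ref{lem:function} with $C=L\eta$, so that $C/K=\eta/k$. Define
\[
w_n=\left(\sum_\nu\prod_{i=1}^K\lambda_{g_{i,\nu}}(\cL_i(n))\right)^2.
\]
If $\cL_i(n)$ is prime, then $\lambda_{g_{i,\nu}}(\cL_i(n))=g_{i,\nu}(0)=-\int g_{i,\nu}'$. So Lemma \ref{lem:sums} gives
\[
\sideset{}{^*}\sum_nw_n=(I(F)+o(1))\frac x{WB^K},\qquad\sideset{}{^*}\sum_n\mathbf 1_{\mathbb P}(\cL_i(n))w_n=(J_i(F)+o(1))\frac x{WB^K}.
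\]
Choose a smooth $G$ with $G(0)=1$, $s(G)\le1/4-2\delta$ and $\int (G')^2\le4+O(\delta)$, by smoothing a linear function. For $i\ne j$,
\[
\mathbf 1_{\mathbb P}(\cL_i(n))\mathbf 1_{\mathbb P}(\cL_j(n))w_n\le\mathbf 1_{\mathbb P}(\cL_i(n))\lambda_G(\cL_j(n))^2\Bigg(\sum_\nu g_{i,\nu}(0)g_{j,\nu}(0)\prod_{l\ne i,j}\lambda_{g_{l,\nu}}(\cL_l(n))\Bigg)^2.
\]
When the square is expanded, the supports in each term add up to at most $1/2-2\delta$. By Lemma \ref{lem:sums}(2),
\[
\sideset{}{^*}\sum_n\mathbf 1_{\mathbb P}(\cL_i(n))\mathbf 1_{\mathbb P}(\cL_j(n))w_n\le\big((4+O(\delta))J_{ij}(F)+o(1)\big)\frac x{WB^K}.
\]

Now choose $n$ in the range of $\sum^*$ with probability proportional to $w_n$, and consider the set of $i$ for which $\cL_i(n)$ is prime. Its distribution converges along some sequence $x\to\infty$. Let $\cP$ have the limiting distribution. Then (1) holds. Each index lies in $\cP$ with probability $(1+O(\delta))\eta/k$, and each pair of distinct indices with probability at most $(4+O(\delta))\eta^2/k^2$. Summing over the indices in the bins gives (2).
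\end{proof}

\section{Clearing an Interval}\label{sec:construction}
Our intervals have bounded length, so the Chinese Remainder Theorem can take the place of an Erd\H{o}s--Rankin construction, as in \cite{BFT}.

\begin{lem}\label{lem:crt}
Let $q,L,k,\ell\ge1$, and let $A\ge1$ be coprime to $q$. For $b\in[L]$, let $D_b$ be a positive divisor of $A$ and let $c_b\in\units q$. There are a linear form $N(n)$ and integers
\[
0<y_{1,1}<\cdots<y_{1,k}<y_{2,1}<\cdots<y_{L,k}=H
\]
with the following properties, for all integers $n$.
\begin{enumerate}
\item The polynomials $\cL_{b,j}(n)=(N(n)+y_{b,j})/D_b$ are an admissible family of linear forms, and their values are coprime to $A$.
\item $N(n)+y_{b,j}\equiv c_b\Mod q$.
\item If $z\in[H]$ is not one of the $y_{b,j}$, then $N(n)+z$ is divisible by $\ell+1$ distinct primes which do not divide $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P$ be the product of the primes $p\le Lk$ not dividing $qA$. Choose the $y_{b,j}$ in increasing order so that
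\[
y_{b,j}\equiv c_b\Mod q,\qquad y_{b,j}\equiv D_b\Mod{A^2},\qquad y_{b,j}\equiv1\Mod P.
\]
For each other $z\in[H]$, let $P_z$ be a product of $\ell+1$ primes exceeding $H+qAP$, with no prime used twice. Put $M=qA^2P\prod_zP_z$, choose $N_0$ with
\[
N_0\equiv0\Mod{qA^2P},\qquad N_0\equiv-z\Mod{P_z}\quad\text{for every such }z,
\]
and let $N(n)=Mn+N_0$. Then (2) and (3) hold. The $\cL_{b,j}$ have integer coefficients and distinct roots. Their values are $1$ modulo $A^2/D_b$, and hence $1$ modulo $A$.

No prime dividing $qAP$ divides a value of $\cL_{b,j}$. The same is true of a prime $p\mid P_z$, since $N(n)+y_{b,j}\equiv y_{b,j}-z\Mod p$ and $0<|y_{b,j}-z|<p$. Any prime not dividing $M$ exceeds $Lk$, and each of the $Lk$ forms has only one root modulo this prime. So the family is admissible.
\end{proof}

\section{Random Colourings of a Grid}\label{sec:entropy}
A \emph{line} in $[r]^d$ is obtained by fixing all coordinates but one. We list its points as $v^{(1)},\ldots,v^{(r)}$, according to the value of the free coordinate.

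Fix $r\ge2$ and a finite set $\Gamma$ of colours. A \emph{marked colouring} of $[r]^d$ is a family of random variables
\[
Z_v=(\kappa_v,\xi_v)\in\Gamma\times\{0,1\},\qquad v\in[r]^d,
\]
in which the colours $\kappa_v$ are independent and uniformly distributed. No assumption is made on the marks $\xi_v$, which may depend on the entire colouring. Its \emph{line distribution} is the distribution of $(Z_{v^{(1)}},\ldots,Z_{v^{(r)}})$ on a uniformly random line, chosen independently of the $Z_v$.

For an array $g=(g_j(\gamma))\in[0,1]^{[r]\times\Gamma}$, let $\pi_g$ be the following distribution on $(\Gamma\times\{0,1\})^r$. The $r$ coordinates are independent. The $j$-th has a uniformly random colour $\gamma$, and given this colour its mark is $1$ with probability $g_j(\gamma)$.

The next lemma says that in high dimension every line distribution is close to a mixture of the $\pi_g$. Its proof uses the principle that conditioning on a random sample removes correlations. This is due to Montanari \cite{Mon} and to Raghavendra and Tan \cite{RT}; Brand\~ao and Harrow \cite{BH} gave a version for graphs of large degree. We also need the sample to be so sparse that it reveals almost nothing about a typical colour.

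\begin{lem}\label{lem:entropy}
For each $d\ge1$, let a marked colouring of $[r]^d$ be given. Then there is a random array $g\in[0,1]^{[r]\times\Gamma}$ such that, along some sequence $d\to\infty$, the line distributions converge to $\E\,\pi_g$.
\end{lem}

\begin{proof}
Write $V=[r]^d$ and $h=\log(2|\Gamma|)$, and for $S\subseteq V$ write $Z_S=(Z_v)_{v\in S}$. Let $R\ge2$ be an integer and put $\rho=R^{-2}$. Let $S_1,\ldots,S_R$ be random subsets of $V$, each containing each point with probability $\rho$, all these choices being independent of each other and of the $Z_v$. For $0\le i\le R$, put
\[
Y_i=(S_1,Z_{S_1},\ldots,S_i,Z_{S_i}).
\]

\emph{Step 1: the points of a line are nearly independent.} Fix $v\in V$ and $i<R$. There are $d$ lines $T$ through $v$, and the sets $T\setminus\{v\}$ are disjoint. So the probability that none of these sets lies in $S_{i+1}$ is $\theta=(1-\rho^{r-1})^d$. Choose a line uniformly among those with $T\setminus\{v\}\subseteq S_{i+1}$, or among all $d$ lines if there is none. By symmetry this line is uniformly distributed, and it is independent of $(Z_V,Y_i)$. Since conditioning on more variables reduces entropy,
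\[
\Ent(Z_v\mid Y_{i+1})\le\frac1d\sum_{T\ni v}\Ent(Z_v\mid Y_i,Z_{T\setminus\{v\}})+h\theta.
\]
Equivalently,
\[
\frac1d\sum_{T\ni v}\Inf(Z_v;Z_{T\setminus\{v\}}\mid Y_i)\le\Ent(Z_v\mid Y_i)-\Ent(Z_v\mid Y_{i+1})+h\theta.
\]
The differences on the right sum over $i$ to at most $h$. Averaging over $v$, we find an $i<R$ such that $Y=Y_i$ satisfies
\begin{equation}\label{eq:step1}
\E_T\sum_{v\in T}\Inf(Z_v;Z_{T\setminus\{v\}}\mid Y)\le rh\left(\frac1R+\theta\right),
\end{equation}
where $\E_T$ is the average over all lines.

\emph{Step 2: the colours stay nearly uniform.} The sets $S_1,\ldots,S_R$ are independent of the colouring, and their union has expected size at most $R\rho|V|=|V|/R$. Hence $\Inf((\kappa_v)_{v\in V};Y)\le h|V|/R$, and so
\[
\sum_{v\in V}\Ent(\kappa_v\mid Y)\ge\Ent((\kappa_v)_{v\in V}\mid Y)\ge|V|\log|\Gamma|-\frac{h|V|}R.
\]
Every point lies on the same number of lines, so
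\begin{equation}\label{eq:step2}
\E_T\sum_{v\in T}\big(\log|\Gamma|-\Ent(\kappa_v\mid Y)\big)\le\frac{rh}R.
\end{equation}

\emph{Step 3: the mixture.} Given $Y$ and a line $T=\{v^{(1)},\ldots,v^{(r)}\}$, define an array by
\[
g_j(\gamma)=\Pr(\xi_{v^{(j)}}=1\mid\kappa_{v^{(j)}}=\gamma,\ Y),
\]
with the value $0$ if the conditioning event has probability zero. The Kullback--Leibler divergence of the conditional distribution of $Z_T$ from $\pi_g$, averaged over $Y$, equals
\begin{multline*}
\sum_{v\in T}\big(\log|\Gamma|+\Ent(\xi_v\mid\kappa_v,Y)\big)-\Ent(Z_T\mid Y)\\
=\sum_{v\in T}\big(\log|\Gamma|-\Ent(\kappa_v\mid Y)\big)+\Bigg(\sum_{v\in T}\Ent(Z_v\mid Y)-\Ent(Z_T\mid Y)\Bigg).
\end{multline*}
By the chain rule, the last bracket is at most $\sum_{v\in T}\Inf(Z_v;Z_{T\setminus\{v\}}\mid Y)$. By \eqref{eq:step1} and \eqref{eq:step2}, the divergence is therefore at most $rh(2/R+\theta)$ on average over $T$ and $Y$. Pinsker's inequality and convexity show that the line distribution is within $(rh(2/R+\theta))^{1/2}$ of $\E_{T,Y}\,\pi_g$ in total variation.

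For fixed $R$ we have $\theta\to0$ as $d\to\infty$. So this distance tends to $0$ if $R$ tends to infinity slowly enough with $d$. The arrays $g$ lie in a fixed compact cube, so along a subsequence they converge in distribution. Since $\pi_g$ is continuous in $g$, the lemma follows.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem is false. Then each $U\subseteq\units q$ with $\mu(U)\ge1/4$ contains the entries of a pattern $\mathbf a(U)$ which is not $\ell$-attainable. Any extension of such a pattern is also not $\ell$-attainable, so we may assume that the $\mathbf a(U)$ have a common length $m\ge2$.

Let $\vartheta$ be the largest value of $\mu(U)$ which is less than $1/4$. Choose $0<\eta<1/10$ and then an integer $J$ such that
\begin{equation}\label{eq:choice}
\frac{(1-7\eta)^2}{4+2\eta}>\vartheta+\frac{2^{\varphi(q)}m}J.
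\end{equation}
Put $r=\lceil m/\eta^3\rceil$, and take the set of colours
\[
\Gamma=\big([J]\times\units q\big)\cup\{*\}.
\]
The colour $(\sigma,c)$ will specify a position $\sigma$ in the interval and a residue class $c$. The colour $*$ will mean that a bin is deleted.

\emph{Step 1: a marked colouring.} Let $d\ge1$. By Dirichlet's theorem we can choose pairwise coprime integers $u_{i,j}$, for $i\in[d]$ and $j\in[r]$, each a product of $\ell-1$ distinct primes congruent to $1$ modulo $q$. Let $A$ be their product. For $v\in[r]^d$, and for a line $T$ through $v$ whose free coordinate is $i_0$, put
\[
D_v=\prod_{i=1}^du_{i,v_i},\qquad D_T=\prod_{i\ne i_0}u_{i,v_i}.
\]
Since $\ell\ge2$, each $u_{i,j}$ exceeds $1$. Hence, for any point $v$ and any line $T$,
\begin{equation}\label{eq:divides}
D_T\mid D_v\quad\Longleftrightarrow\quad v\in T.
\end{equation}
Fix $k$ large enough for Proposition \ref{prop:sieve} to apply with $\e=\eta$ and every $L\le r^d$.

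Colour $[r]^d$ independently and uniformly at random. Given the colouring, make one bin for each point $v$ with $\kappa_v=(\sigma_v,c_v)\ne*$, and order the bins so that $\sigma_v$ is non-decreasing. Apply Lemma \ref{lem:crt} with the divisors $D_v$ and the classes $c_v$, to obtain $N(n)$, $H$ and forms $\cL_{v,j}$. Then choose $\cP$ at random as in Proposition \ref{prop:sieve}. Set $\xi_v=1$ if $v$ has a bin and $X_v=1$, and $\xi_v=0$ otherwise. (If there are no bins, all marks are $0$.) This defines a marked colouring of $[r]^d$.

For integers $X\ge0$ we have $X-X(X-1)\le\mathbf 1_{X=1}\le X$. So, conditionally on the colouring, any point $v$ with a bin, and any other point $v'$ with a bin, satisfy
\begin{equation}\label{eq:marks}
\E\,\xi_v\ge(1-6\eta)\eta,\qquad\E\,\xi_v\xi_{v'}\le(4+\eta)\eta^2.
\end{equation}

\emph{Step 2: forbidden lines.} Call a sequence of colours $(\sigma_1,a_1),\ldots,(\sigma_m,a_m)$ \emph{forbidden} if $\sigma_1<\cdots<\sigma_m$ and $(a_1,\ldots,a_m)$ is one of the $\mathbf a(U)$. We claim that for any line $T$ the following event has probability zero: there are $m$ points of $T$ which have mark $1$ and carry a forbidden sequence of colours, and all other points of $T$ have colour $*$.

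Otherwise, fix a colouring and a value of $\cP$, of positive probability, for which this happens. Let $n$ be one of the infinitely many large integers given by Proposition \ref{prop:sieve}(1). The integers in the interval
\begin{equation}\label{eq:interval}
\left(\frac{N(n)}{D_T},\ \frac{N(n)+H}{D_T}\right]
\end{equation}
are the numbers $(N(n)+z)/D_T$ with $z\in[H]$ and $D_T\mid N(n)+z$. If $z$ is not one of the $y_{v,j}$, this number has more than $\ell$ prime factors, by Lemma \ref{lem:crt}(3). If $z=y_{v,j}$, then $N(n)+z=D_v\cL_{v,j}(n)$ with $\cL_{v,j}(n)$ coprime to $A$. So $D_T\mid D_v$, and $v\in T$ by \eqref{eq:divides}. Conversely, each bin on $T$ gives $k$ integers in \eqref{eq:interval}, namely
\[
\frac{D_v}{D_T}\,\cL_{v,j}(n),\qquad j\in[k].
\]
Here $D_v/D_T$ is a product of $\ell-1$ distinct primes dividing $A$. So this integer is a product of $\ell$ distinct primes if $\cL_{v,j}(n)$ is prime, and has more than $\ell$ prime factors otherwise. It is congruent to $c_v$ modulo $q$, because $D_T\equiv1\Mod q$.

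There are exactly $m$ bins on $T$, and each contains exactly one prime. Hence \eqref{eq:interval} contains exactly $m$ integers with at most $\ell$ prime factors. They are products of $\ell$ distinct primes, their differences do not depend on $n$, and in increasing order they lie in the classes $a_1,\ldots,a_m$. So one of the $\mathbf a(U)$ is $\ell$-attainable. This contradiction proves the claim.

\emph{Step 3: passing to the limit.} The parameters $r$ and $\Gamma$ do not depend on $d$, so Lemma \ref{lem:entropy} gives a random array $g$. By \eqref{eq:marks}, for $\gamma\ne*$ and $j\ne j'$,
\begin{equation}\label{eq:gmoments}
\E\,g_j(\gamma)\ge(1-6\eta)\eta,\qquad\E\,g_j(\gamma)g_{j'}(\gamma)\le(4+\eta)\eta^2.
\end{equation}
Let $\gamma_1,\ldots,\gamma_m$ be forbidden, and let $j_1,\ldots,j_m\in[r]$ be distinct. Consider the event that each coordinate $j_i$ equals $(\gamma_i,1)$ and that all other coordinates have colour $*$. Under $\E\,\pi_g$ it has probability $|\Gamma|^{-r}\,\E\prod_ig_{j_i}(\gamma_i)$, and by Step 2 this is zero. Thus, almost surely,
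\begin{equation}\label{eq:zero}
\prod_{i=1}^mg_{j_i}(\gamma_i)=0\qquad\text{for all forbidden }\gamma_1,\ldots,\gamma_m\text{ and distinct }j_1,\ldots,j_m.
\end{equation}

\emph{Step 4: the second moment.} Define
\[
\overline g(\gamma)=\frac1r\sum_{j=1}^rg_j(\gamma),\qquad U_\sigma=\left\{c\in\units q:\overline g(\sigma,c)\ge\frac mr\right\}.
\]
By \eqref{eq:gmoments} and the choice of $r$, for $\gamma\ne*$ we have
\[
\E\,\overline g(\gamma)-\frac mr\ge(1-7\eta)\eta,\qquad\E\,\overline g(\gamma)^2\le(4+\eta)\eta^2+\frac1r\le(4+2\eta)\eta^2.
\]
We bound $\Pr(c\in U_\sigma)$ from below by \eqref{eq:PZ}, and average over $c$ with respect to $\mu$. This gives
\begin{equation}\label{eq:lower}
\E\,\mu(U_\sigma)\ge\frac{(1-7\eta)^2}{4+2\eta}\qquad(\sigma\in[J]).
\end{equation}

On the other hand, if $c\in U_\sigma$, then $g_j(\sigma,c)>0$ for at least $m$ values of $j$. Suppose that $U_{\sigma_1}=\cdots=U_{\sigma_m}=U$ for some $\sigma_1<\cdots<\sigma_m$ and some $U$ with $\mu(U)\ge1/4$. Writing $\mathbf a(U)=(a_1,\ldots,a_m)$, we can choose distinct $j_1,\ldots,j_m$ in turn so that $g_{j_i}(\sigma_i,a_i)>0$. This contradicts \eqref{eq:zero}. Hence, almost surely, $\mu(U_\sigma)\le\vartheta$ for all but at most $2^{\varphi(q)}m$ values of $\sigma$, and
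\[
\frac1J\sum_{\sigma=1}^J\E\,\mu(U_\sigma)\le\vartheta+\frac{2^{\varphi(q)}m}J.
\]
Together with \eqref{eq:lower}, this contradicts \eqref{eq:choice}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complete}]
Let $U\subseteq\units Q$ be a set given by Theorem \ref{thm:main}, and let $q\mid Q$. Any pattern whose entries lie in the image of $U$ modulo $q$ lifts to a pattern with entries in $U$, and so is $\ell$-attainable. Thus if $q$ is not $\ell$-complete, then $U$ misses some reduced class $a_q$ modulo $q$. In particular, $1$ and $2$ are $\ell$-complete.

For (2), take $Q=q_1\cdots q_t$ and let $\mu$ be uniform. By the Chinese Remainder Theorem,
\[
\frac14\le\mu(U)\le\prod_{i=1}^t\left(1-\frac1{\varphi(q_i)}\right)\le\exp\left(-\sum_{i=1}^t\frac1{\varphi(q_i)}\right).
\]
Part (1) follows, since $\frac12\cdot\frac12\cdot\frac34<\frac14$.

For (4), let $q_1,\ldots,q_t$ be exceptional primes and let $Q$ be their product. Let $\mu$ be the product of the uniform measures on the images of $\mathcal A$ modulo the $q_i$. The set $U$ misses an element of each image, so $1/4\le(1-1/s)^t$ and $t\le s\log4$.

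For (3) we use the compression argument of Rogers \cite[Chapter V, \S3]{HR}. Let $\mathcal B$ be the set of moduli which are not $\ell$-complete. It is closed under taking multiples. Let $\mathcal B'$ be a finite non-empty subset, with least common multiple $Q$. By Theorem \ref{thm:main}, a uniformly random $n\in\units Q$ satisfies
\begin{equation}\label{eq:union}
\Pr\big(n\equiv a_q\Mod q\text{ for some }q\in\mathcal B'\big)\le\frac34.
\end{equation}
The coordinates of $n$ modulo the prime powers $p^f\,\|\,Q$ are independent. Take one such prime. Replace its coordinate by a uniformly random element of $\mathbb Z/p^f\mathbb Z$. For each $q\in\mathcal B'$, with $p^e\,\|\,q$ and $e\ge0$, replace the condition $n\equiv a_q\Mod{p^e}$ by $n\equiv0\Mod{p^e}$.

This does not increase the probability in \eqref{eq:union}. Indeed, fix the other coordinates, and consider those $q$ whose conditions at the other primes hold. If there are any, let $e$ be the least of their exponents at $p$. The conditional probability was at least $1/\varphi(p^e)$ before the change, and is exactly $p^{-e}$ after it.

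Doing this for every $p\mid Q$ shows that the multiples of $\mathcal B'$ have density at most $3/4$. By the theorem of Davenport and Erd\H{o}s \cite{DE}, the set of multiples of any sequence has a logarithmic density, equal to the supremum of the densities of the sets of multiples of its finite subsets. So $\mathcal B$ has logarithmic density at most $3/4$.
\end{proof}

\begin{rem}
The constant $1/4$ is the reciprocal of the constant $4$ in Proposition \ref{prop:sieve}. Any smaller constant there would show that one of $3$ and $4$ is $\ell$-complete. Merikoski \cite{Mer} obtained $3.99$ for forms with equal leading coefficients by using Chen's sieve; we have not adapted that argument to our forms. The restriction $\ell\ge2$ is essential to the method, since \eqref{eq:divides} fails when all the multipliers equal $1$.
\end{rem}

\section{The Number of Patterns Attained by the Primes}\label{sec:count}
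\begin{prop}\label{prop:count}
For all integers $q\ge3$ and $m,s\ge1$,
\[
\cN(q,m)\ge\left(\frac{\varphi(q)^{1-200/s}}{9s}\right)^m.
\]
\end{prop}

\begin{proof}
Put $L=2sm$, $\eta=1/s$ and $\e=1/10$, and let $k$ be large. Take any sequence $\mathbf c=(c_1,\ldots,c_L)$ of reduced classes modulo $q$, and apply Lemma \ref{lem:crt} with $A=D_b=\ell=1$. For large $n$, the primes in $(N(n),N(n)+H]$ are exactly the prime values of the $\cL_{b,j}(n)$. They appear in order of their bins, and those in bin $b$ are congruent to $c_b$.

With $\cP$ and $X_b$ as in Proposition \ref{prop:sieve}, let
\[
S=\sum_{b=1}^LX_b,\qquad R=\sum_{b=1}^L\max(X_b-1,0)\le\frac12\sum_{b=1}^LX_b(X_b-1).
\]
Since $\eta L=2m$, we have
\[
\E S\ge1.8m,\qquad\E S^2\le4.1(2m)^2+2.2m\le19m^2,\qquad\E R\le4.1m/s.
\]
By \eqref{eq:PZ}, $\Pr(S\ge m)\ge0.64/19>1/30$. By Markov's inequality, $\Pr(R>200m/s)<1/30$. So there is a value of $\cP$, of positive probability, with $S\ge m$ and $R\le200m/s$. Let $b_1\le\cdots\le b_m$ be the bins of its first $m$ elements. These take at least $m-200m/s$ distinct values, and by Proposition \ref{prop:sieve}(1) the pattern $(c_{b_1},\ldots,c_{b_m})$ is attained by the primes.

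We have associated to each $\mathbf c$ an attained pattern and a non-decreasing sequence $(b_i)$ in $[L]$. The number of such sequences is
\[
\binom{L+m-1}m\le(e(2s+1))^m\le(9s)^m.
\]
The pattern and the sequence together determine at least $m-200m/s$ entries of $\mathbf c$. Therefore
\[
\varphi(q)^L\le\cN(q,m)\,(9s)^m\,\varphi(q)^{L-m+200m/s},
\]
which is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
For (i), take $s=\lceil200\log q\rceil$ in Proposition \ref{prop:count}. Then $\varphi(q)^{200/s}\le e$ and $9es\le5000\log q$.

For (ii), note that every block of consecutive entries of an attained pattern is attained, and so is the reduction of an attained pattern modulo a divisor of the modulus. Hence
\begin{align}
\cN(q,m+m')&\le\cN(q,m)\,\cN(q,m'),\label{eq:subm}\\
\cN(q_1q_2,m)&\le\cN(q_1,m)\,\cN(q_2,m)\qquad\text{if }\gcd(q_1,q_2)=1.\label{eq:subq}
\end{align}
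By \eqref{eq:subm} and Fekete's lemma, $m^{-1}\log\cN(q,m)$ converges to its infimum. Write this infimum as $\log\varphi(q)-\Delta(q)$. Then $\Delta(q)\ge0$, and
\begin{equation}\label{eq:allm}
\cN(q,m)\ge\big(\varphi(q)e^{-\Delta(q)}\big)^m\qquad\text{for every }m\ge1.
\end{equation}
Letting $m\to\infty$ in \eqref{eq:subq} gives $\Delta(q_1)+\Delta(q_2)\le\Delta(q_1q_2)$ for coprime $q_1,q_2$. Part (i) gives $\Delta(q)\le\log(5000\log q)$. Now let $X\ge3$, and take $Q=\prod_{p\le X}p\le4^X$. We obtain
\begin{equation}\label{eq:budget}
\sum_{p\le X}\Delta(p)\le\Delta(Q)\le\log(5000X\log4)\le\log X+9.
\end{equation}

We may assume that $X$ is large in terms of $\e$. Let $q\in(\sqrt X,X]$ be a prime for which the inequality in (ii) fails for some $m$. By \eqref{eq:allm} and the bound $e^{-\Delta}\ge1-\Delta$, we must have
\[
\Delta(q)>\frac{(\log q)^{2+\e}}{\varphi(q)}\ge\frac{(\frac12\log X)^{2+\e}}X.
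\]
By \eqref{eq:budget} there are $O_\e(X/(\log X)^{1+\e})$ such primes. The primes up to $\sqrt X$ are absorbed in this bound.
\end{proof}

\end{document}
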